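\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Real}{\operatorname{Real}}
\newcommand{\wh}{\widehat}
\newcommand{\X}{\mathcal{X}}

\begin{document}

\title{From polynomial equations to hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a universality theorem for the deformation spaces of convex cocompact hyperbolic $n$-manifolds, for every $n\ge 4$. Every singularity defined over the real algebraic numbers occurs, reduced or not, with no extra smooth factor. Every compact connected real algebraic set is homeomorphic to an entire deformation space. The same construction shows that the density theorem and Sullivan's stability theorem for Kleinian groups fail in these dimensions. The groups are assembled like mechanical linkages, and their rigid parts are fundamental groups of compact hyperbolic manifolds with totally geodesic boundary.
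\end{abstract}

\maketitle

\section{Introduction}

In dimension $3$ the deformations of a convex cocompact hyperbolic manifold are well understood. By the theory of Ahlfors and Bers they form a smooth manifold, parametrized by the conformal structures on the surfaces at infinity \cite{And}. Moreover, the geometrically finite groups govern all the others. The density theorem \cite{BB,NS,Oh} says that every finitely generated Kleinian group is an algebraic limit of geometrically finite ones. Sullivan's stability theorem \cite{Su} says that a non-rigid group is geometrically finite if all of its small deformations are faithful.

In dimension at least $4$ one has instead a collection of examples and rigidity theorems, surveyed in \cite{Ka}. Johnson and Millson \cite{JM} found singular deformation spaces by bending along intersecting hypersurfaces. Kerckhoff and Storm \cite{KS1} removed two walls from the ideal $24$-cell and obtained a reflection group with a smooth curve of deformations, on which lie infinitely many infinitesimally rigid groups of infinite covolume. This family was studied further in \cite{MR,RS}. Kerckhoff and Storm later proved that compact hyperbolic manifolds with totally geodesic boundary are always infinitesimally rigid in these dimensions \cite{KS2}. One aim of \cite{KS1} was to learn what form a general deformation theory could take in dimension $4$.

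We will show that, in every dimension $n\geq 4$, such a theory contains all of real algebraic geometry. Let $G=\Isom(\Hn)$. The solution set of a system of equations will always carry the structure given by those equations, so it need not be reduced. By the \emph{deformation space} of a convex cocompact manifold $\Hn/\Gamma$ we mean the component of the inclusion in the space of conjugacy classes of faithful convex cocompact representations of $\Gamma$.

\begin{thm}\label{main}
Let $n\ge 4$. Let $X\subset\R^N$ be defined by polynomials with real algebraic coefficients, and let $K\subset X$ be compact and nonempty. There are a torsion-free group $\Gamma$, a neighborhood $U$ of $K$ in $X$, and faithful convex cocompact representations $\rho_x:\Gamma\to G$, $x\in U$, such that
\[ G\times U\to\Hom(\Gamma,G),\qquad (g,x)\mapsto g\rho_xg^{-1}, \]
is an isomorphism of real analytic spaces onto an open subset. Consequently:
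\begin{enumerate}
\item\label{m1} Every germ $(X,x)$ is the germ of $\Hom(\Gamma,G)/G$ at the holonomy of a convex cocompact hyperbolic $n$-manifold.
\item\label{m2} There are convex cocompact hyperbolic $n$-manifolds which are locally rigid but not infinitesimally rigid.
\item\label{m3} If $X$ is compact, it is isomorphic to a union of components of some $\Hom(\Gamma,G)/G$ consisting entirely of faithful convex cocompact representations.
\item\label{m4} Every compact connected real algebraic set, and in particular every closed connected smooth manifold, is homeomorphic to the deformation space of a convex cocompact hyperbolic $n$-manifold.
\end{enumerate}
\end{thm}

Part (\ref{m1}) is a complete list of the germs at representations with trivial centralizer, because a slice for the conjugation action can be cut out by linear equations with rational coefficients. In part (\ref{m3}) we make no claim about the remaining components.

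The construction also applies to groups which are not geometrically finite.

\begin{thm}\label{second}
Let $n\ge 4$.
\begin{enumerate}
\item\label{s1} Let $\Pi<G$ be a finitely generated, torsion-free, discrete group with algebraic matrix entries, whose domain of discontinuity has an invariant component. Then $\Pi$ is a retract of a finitely generated, torsion-free, discrete group $\Gamma<G$ which is infinitesimally rigid. If $\Pi$ is convex cocompact, so is $\Gamma$.
\item\label{s2} For every compact $X\neq\emptyset$ as in Theorem \ref{main} there is a torsion-free group $\Gamma$ such that $\Hom(\Gamma,G)/G$ contains two open and closed copies of $X$. One consists of faithful convex cocompact representations. The other consists of discrete, faithful, geometrically infinite representations.
\end{enumerate}
\end{thm}

When $X$ is a point, part (\ref{s2}) gives a convex cocompact group with a discrete faithful representation that is not a limit of geometrically finite ones. When $X$ is a circle, it gives a non-rigid geometrically infinite group all of whose deformations are discrete and faithful. Thus both the density theorem and the stability theorem fail in every dimension $n\ge4$.

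Results like Theorem \ref{main} are called universality theorems, or Murphy's laws \cite{Mn,Va}. The contrast with Ahlfors--Bers theory is like the contrast between realization spaces of $4$-polytopes and of $3$-polytopes \cite{RG}. The closest earlier results that we know are those of Kapovich and Millson \cite{KM1,KM3}, who found arbitrary singularities, up to smooth factors, in representation varieties of Artin groups and of $3$-manifold groups. Their representations are not discrete embeddings. Here the equations have to be encoded in a torsion-free group, by relations that are compatible with a faithful discrete action.

The construction takes place on the sphere at infinity. Every round ball defined over $\mathbb{Q}(\sqrt2)$ contains the limit set of a group which is rigid by \cite{KS2}. When two such balls cross, their groups share a subgroup with trivial centralizer, so neither can move relative to the other. A string of balls therefore behaves like a rigid wire. We thread such wires through the conformal boundary of a Schottky group. That boundary has dimension at least $3$, so the wires can be kept apart, and each wire freezes the holonomy of the loops it carries. The result is a linkage, in the spirit of \cite{KM2}, and we design it to solve the given equations.

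Section \ref{prelim} contains background, and Section \ref{balls} constructs the rigid groups. Section \ref{frameworks} introduces frameworks, which are our linkages, and places balls along them. In Section \ref{group} we define a group whose representations are locally the positions of a given framework. Section \ref{discrete} proves that these representations are discrete and faithful. Sections \ref{rotations} and \ref{assembly} turn polynomial equations into frameworks. Theorem \ref{main} is proved in Section \ref{spaces} and Theorem \ref{second} in Section \ref{degenerate}.

\section{Preliminaries}\label{prelim}

Throughout the paper $n\ge4$.

\subsection{Hyperbolic space and discrete groups}\label{basics}

Let $k=\mathbb{Q}(\sqrt2)$. We give $\R^{n+1}$, with basis $e_0,\dots,e_n$, the quadratic form
\[ -\sqrt2\,x_0^2+x_1^2+\dots+x_n^2, \]
and use the hyperboloid model of $\Hn$. Then $G$ is a group of matrices, and \emph{rational} will mean defined over $k$. The group $G(k)$ of rational elements is dense in $G$, since $G$ is generated by reflections. The elements with entries in $\mathbb{Z}[\sqrt2]$ form a cocompact lattice $\Delta$, which is commensurated by $G(k)$.

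We fix a point $o\in\Hn$ and write $S$ for the sphere at infinity. A \emph{ball} is a closed round ball $D\subset S$, and $Q(D)$ is the closed half-space over it. The ball is rational if the hyperplane $\partial Q(D)$ is rational. Two balls \emph{cross} if their hyperplanes meet transversely in $\Hn$.

We write $\Lambda$ and $\Omega$ for limit sets and domains of discontinuity. An \emph{invariant component} is a component of $\Omega$ preserved by the whole group; for the trivial group it is $S$. A representation of a finitely generated group is convex cocompact exactly when its orbit map is a quasi-isometric embedding. We use two standard facts about convex cocompact groups.
\begin{enumerate}
\item[(A)] If two of them lie in a common discrete group, their intersection is convex cocompact, and its limit set is the intersection of their limit sets \cite{SS}. The same then holds if they lie in commensurable lattices.
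\item[(B)] If finitely many of them have disjoint limit sets, there is a finite set of nontrivial elements such that any finite index subgroups avoiding this set generate their free product, and it is convex cocompact. This is a form of Klein's combination theorem; see \cite{Mas,Gi,BC}.
\end{enumerate}

\subsection{Representation varieties and infinitesimal rigidity}\label{varieties}

Solution sets of equations, such as $\Hom(\Gamma,G)$, are regarded as real analytic spaces whose ideals are generated by the given equations. An \emph{open embedding} is an isomorphism onto an open subspace. It preserves Zariski tangent spaces and nilpotents.

The Zariski tangent space to $\Hom(\Gamma,G)$ is the space of cocycles with values in the Lie algebra $\mathfrak g$. A representation is infinitesimally rigid if $H^1(\Gamma;\mathfrak g)=0$. We need two more facts, about a finitely generated group $H<G$.
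\begin{enumerate}
\item[(C)] The equations saying that $g$ commutes with the generators of $H$ define the centralizer of $H$ as a reduced manifold. This holds because the orbit map for conjugation has constant rank.
\item[(D)] If $H$ is infinitesimally rigid and has trivial centralizer, the orbit map $G\to\Hom(H,G)$ is an open embedding \cite{We}. Indeed, the Zariski tangent space has dimension $\dim G$, so $\Hom(H,G)$ lies locally in a manifold of that dimension, and the orbit map is an injective immersion.
\end{enumerate}

\subsection{Proper convergence}

Let $\rho:F\to G$ be discrete and faithful. We say that $\rho_j\to\rho$ \emph{properly} if $\rho_j\to\rho$ and, along every subsequence and for all distinct $f_j\in F$, the points $\rho_j(f_j)o$ accumulate only in $\Lambda(\rho)$. This does not depend on $o$. Applying it to $f_j$ and to $f_j^{-1}$ gives the following.
\begin{enumerate}
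\item[(E)] If $\rho_j\to\rho$ properly and the $f_j$ are distinct, a subsequence of $\rho_j(f_j)$ converges to a point of $\Lambda(\rho)$, uniformly on compact subsets of $(\Hn\cup S)\setminus\Lambda(\rho)$.
\end{enumerate}

\begin{lem}\label{klein}
Let $\Pi$ be finitely generated and torsion-free, and let $\sigma:\Pi\to G$ be discrete and faithful with an invariant component $\Omega_0$. Let $F$ be the free product of $\Pi$ and the free group on finitely many letters $t$. Suppose $B_t^\pm\subset\Omega_0$ are balls such that all the balls $\sigma(\pi)B_t^\pm$ are pairwise disjoint. Let $\rho:F\to G$ extend $\sigma$, and suppose $\rho(t)$ maps the closure of $S\setminus B_t^-$ into the interior of $B_t^+$.
\begin{enumerate}
\item The representation $\rho$ is discrete and faithful, with an invariant component.
\item If $\rho_j\to\rho$, and $\rho_j|_\Pi\to\sigma$ properly, then $\rho_j\to\rho$ properly. For large $j$, if $\rho_j|_\Pi$ is convex cocompact then so is $\rho_j$.
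\end{enumerate}
\end{lem}

\begin{proof}
By Klein's combination theorem, $\rho$ is discrete and faithful, and it is convex cocompact if $\sigma$ is. Remove from $\Omega_0$ the $\sigma(\Pi)$-translates of the interiors of $B_t^-$ and of $\rho(t)(S\setminus B_t^-)$. What remains is a connected $\sigma(\Pi)$-invariant subset of $\Omega(\rho)$ which meets its image under each $\rho(t)$. The union of its $\rho(F)$-translates is connected, and this proves (1).

Choose $o$ outside all translates of the half-spaces $Q(B_t^\pm)$ by $\sigma(\Pi)$. By (E), for large $j$ their translates by $\rho_j(\Pi)$ are still pairwise disjoint and miss $o$, even if the balls are slightly enlarged. So Klein's theorem applies to $\rho_j$, which gives the last assertion. Write elements of $F$ in normal form, with syllables $t^{\pm1}$ and nontrivial elements of $\Pi$. If $f$ begins with $t^{\pm1}$, then $\rho_j(f)o\in Q(B_t^\pm)$.

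Let the $f_j$ be distinct. After passing to a subsequence there are two cases. In the first, $f_j=u\pi_jf_j'$ in normal form, with $u$ fixed and the $\pi_j\in\Pi$ distinct. Then $\rho_j(f_j)o$ accumulates in $\rho(u)\Lambda(\sigma)$ by (E). In the second, the $f_j$ converge to an infinite normal form. For each of its prefixes $ut^{\pm1}$, every accumulation point lies in the closure of $\rho(u)Q(B_t^\pm)$. These half-spaces are nested, with successive boundaries a definite distance apart, and each meets $\rho(F)o$. They therefore shrink to a point of $\Lambda(\rho)$.
\end{proof}

\section{A rigid group in every ball}\label{balls}

Our two main tools from the literature are the following.

\begin{thm}[Kerckhoff--Storm \cite{KS2}]\label{ks}
The holonomy of a compact hyperbolic $n$-manifold with totally geodesic boundary is infinitesimally rigid when $n\ge4$.
\end{thm}

\begin{thm}[Bergeron--Haglund--Wise \cite{BHW}]\label{bhw}
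The lattice $\Delta$ has a torsion-free subgroup $\Delta_1$ of finite index such that every convex cocompact subgroup of $\Delta_1$ is a retract of a finite index subgroup of $\Delta_1$.
\end{thm}

Let $D$ be a rational ball. The stabilizer of $\partial Q(D)$ in $\Delta_1$ acts cocompactly on this hyperplane, and it is separable by Theorem \ref{bhw}. Hence, as in \cite{Mi}, there is an orientation-preserving subgroup $\Delta_D<\Delta_1$ of finite index under which any two translates of $\partial Q(D)$ are equal or disjoint. These translates cut $\Hn$ into convex chambers. Let $C_D$ be the closed chamber in $Q(D)$ adjacent to $\partial Q(D)$, and let $H(D)$ be its stabilizer in $\Delta_D$.

The quotient $C_D/H(D)$ is a compact manifold with totally geodesic boundary. So $H(D)$ is convex cocompact, and its limit set is the ideal boundary of $C_D$, which lies in $D$. By Theorem \ref{ks}, every finite index subgroup of $H(D)$ is infinitesimally rigid.

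\begin{lem}\label{overlap}
Let $D,D'$ be rational balls and $c\in G(k)$, and suppose that $D$ and $cD'$ cross. Then $H(D)\cap cH(D')c^{-1}$ is convex cocompact, with limit set $\Lambda(H(D))\cap c\Lambda(H(D'))$. Its finite index subgroups have trivial centralizer in $G$.
\end{lem}

\begin{proof}
The first assertion is (A). Near a point of $\partial Q(D)\cap\partial Q(cD')$ the convex set $C=C_D\cap cC_{D'}$ is the intersection of two transverse half-spaces, so it has nonempty interior. It is bounded by a locally finite family of hyperplanes, at most two of which pass through any point. Thus every point of $C$ is interior to a segment in $C$. In the projective model, the extreme points of the closure of $C$ therefore lie on $S$, and so in $\Lambda(H(D))\cap c\Lambda(H(D'))$. The convex hull of this limit set contains $C$. An isometry centralizing a finite index subgroup fixes the limit set pointwise, hence fixes $C$ pointwise, and is the identity.
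\end{proof}

In particular, finite index subgroups of $H(D)$ have trivial centralizer.

\section{Frameworks}\label{frameworks}

Let $F$ be a finitely generated torsion-free group. A \emph{framework} over $F$ is a finite graph $Y$ in which each oriented edge $y$ carries a label $(f_y,c_y)\in F\times G$. The reversed edge $\bar y$ carries $(f_y^{-1},c_y^{-1})$. The framework is rational if every $c_y$ is rational. A \emph{realization} consists of a representation $\rho:F\to G$ and an element $g_v\in G$ for each vertex $v$, such that
\begin{equation}\label{edge}
\rho(f_y)\,g_w=g_v\,c_y\qquad\text{for every edge $y$ from $v$ to $w$.}
\end{equation}
These equations define a space $\Real(Y)$. The group $G$ acts on it by conjugating $\rho$ and multiplying the $g_v$ on the left. We \emph{subdivide} an edge $y$ by replacing it with a path labeled $(1,1),\dots,(1,1),(f_y,c_y)$. This does not change $\Real(Y)$.

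Let $\widetilde Y$ be the $F$-cover of $Y$ whose vertices are the pairs $p=(f,v)$, where a lift of $y$ joins $(f,v)$ to $(ff_y,w)$. It need not be connected. Given a realization, put $g_p=\rho(f)g_v$. Then $g_{p'}=g_pc_y$ whenever a lift of $y$ runs from $p$ to $p'$.

Suppose that $Y$ has no cycles of length at most $3$. A \emph{beading} assigns to each vertex $v$ a rational ball $D_v$, and a ball $D_v^+$ containing $D_v$ in its interior, so that $D_v$ and $c_yD_w$ cross for every edge $y$ from $v$ to $w$. A realization places balls $D_p=g_pD_v$ and $D_p^+=g_pD_v^+$ at the vertices of $\widetilde Y$. We call it \emph{separated} if $D_p^+$ and $D_{p'}^+$ are disjoint whenever $p$ and $p'$ are distinct and not adjacent. In that case $\rho$ is discrete and faithful, since it moves a ball to pairwise disjoint positions.

\begin{prop}\label{beads}
Let $(\rho,g)$ be a realization of a framework $Y$, where $\rho$ is discrete and faithful with an invariant component. After subdivision, $Y$ has a beading with the following property. Let $Y_j$ be obtained from $Y$ by replacing each $c_y$ with $c_{y,j}\to c_y$. Let $(\rho_j,g_j)$ be realizations of $Y_j$ with $g_j\to g$ and with $\rho_j\to\rho$ properly. Then for large $j$ the same balls form a beading of $Y_j$, and $(\rho_j,g_j)$ is separated.
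\end{prop}

\begin{proof}
Let $\Omega_0$ be the invariant component. Since it is connected, there is an equivariant map $\widetilde Y\to\Omega_0$. The conformally flat manifold $M=\Omega_0/\rho(F)$ has dimension at least $3$, so we may assume that the induced map $Y\to M$ is an embedding which is smooth on the edges. Choose small disjoint round balls about the vertices, and isotope the graph to meet them in radii.

Fix a Riemannian metric in the conformal class of $M$. Along the remaining part of each edge, mark points with spacing close to $\varepsilon$, including the two endpoints. About each marked point place a round ball of radius close to $2\varepsilon/3$. For small $\varepsilon$, consecutive balls cross and all other pairs are disjoint. Subdivide $Y$ at the marked points and lift the balls to $\Omega_0$. Define $D_v$ so that $g_vD_v$ is the ball at $(1,v)$. Since $\rho(F)$ acts properly on $\Omega_0$, we can perturb the $D_v$ to be rational, and choose $D_v^+$, so that $(\rho,g)$ is separated and all $D_p^+$ lie in $\Omega_0$.

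Crossing is an open condition, so these balls form a beading of $Y_j$ for large $j$. Suppose that infinitely many $(\rho_j,g_j)$ are not separated. Along a subsequence, $g_{v,j}D_v^+$ meets $\rho_j(f_j)g_{w,j}D_w^+$, where $(1,v)$ and $(f_j,w)$ are distinct and not adjacent. We may assume that the $f_j$ are constant or distinct. The first case contradicts the fact that $(\rho,g)$ is separated, and the second contradicts (E).
\end{proof}

\section{Defining the group}\label{group}

In this section and the next, $Y$ is a rational beaded framework with at least one separated realization. We will attach to $F$ a finite index subgroup of each $H(D_v)$. These subgroups are chosen in two stages. The first stage fixes the geometry, and the second makes the relevant elements long.

\subsection{The first choice of subgroups}

For an edge $y$ from $v$ to $w$, the limit set of $H(D_v)\cap c_yH(D_w)c_y^{-1}$ lies in $c_yD_w$. As $y$ runs over the edges leaving $v$ these balls are disjoint, because $Y$ has no short cycles and has a separated realization. By (B) and residual finiteness we can choose finite index subgroups
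\[ \wh E_y<H(D_v)\cap c_yH(D_w)c_y^{-1},\qquad \wh E_{\bar y}=c_y^{-1}\wh E_yc_y, \]
so that, for each $v$, those belonging to the edges leaving $v$ generate a convex cocompact free product. By Theorem \ref{bhw}, a finite index subgroup $\wh H_v<H(D_v)$ retracts onto this free product. Projecting to the factors gives homomorphisms
\[ r_y:\wh H_v\to\wh E_y. \]
Each $r_y$ is the identity on $\wh E_y$ and is trivial on the other edge groups at $v$.

Given a realization and $p=(f,v)$, put $o_p=g_po$ and $\wh H_p=g_p\wh H_vg_p^{-1}$. For $x\in\wh H_p$ put $|x|=d(o_p,xo_p)$. If a lift of $y$ runs from $p$ to $p'$, let $\wh E_{pp'}=g_p\wh E_yg_p^{-1}$, a subgroup of $\wh H_p\cap\wh H_{p'}$. If $p$ and $p'$ are not adjacent, let $\wh E_{pp'}$ be trivial.

\begin{lem}\label{corner}
There is a constant $\kappa>0$ such that the following holds in every separated realization. Let $p\ne p'$ and $a\in\wh E=\wh E_{pp'}$. Let $x\in\wh H_p$ be shortest in $x\wh E$, and let $x'\in\wh H_{p'}$ be shortest in $\wh Ex'$. Then
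\begin{equation}\label{straight}
d(x^{-1}o_p,\,ax'o_{p'})\ \ge\ |x|+d(o_p,ao_{p'})+|x'|-\kappa .
\end{equation}
The inequality also holds whenever $p$ and $p'$ are equal or adjacent, $a=1$, and one of $x,x'$ is trivial.
\end{lem}

\begin{proof}
The last assertion is the triangle inequality, since $d(o_p,o_{p'})$ is then bounded. For the rest, recall that if two subsets of $\Hn$ have no common accumulation point on $S$, then all geodesics from one to the other pass within a bounded distance of a given point.

Suppose that $p$ and $p'$ are not adjacent. The orbit $\wh H_po_p$ stays a bounded distance from $Q(D_p)$, and likewise for $p'$. A geodesic from $Q(D_p)$ to $Q(D_{p'})$ leaves $Q(D_p^+)$ before it enters $Q(D_{p'}^+)$. Its part in $Q(D_p^+)$ passes a bounded distance from $o_p$, and its part in $Q(D_{p'}^+)$ passes a bounded distance from $o_{p'}$. The bounds depend only on the finitely many $C_{D_v}$, $D_v$ and $D_v^+$. This gives \eqref{straight}.

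Suppose that $p$ and $p'$ are adjacent. The possible points $x^{-1}o_p$ lie in the Dirichlet domain of $\wh E$ at $o_p$. Since $\wh E$ is convex cocompact, they accumulate only in $\Lambda(\wh H_p)\setminus\Lambda(\wh E)$. By Lemma \ref{overlap} this set is disjoint from $\Lambda(\wh H_{p'})$. Hence, for some constant $\kappa'$,
\[ d(x^{-1}o_p,ax'o_{p'})\ge |x|+d(o_p,ax'o_{p'})-\kappa'. \]
Exchanging the roles of $p$ and $p'$ gives
\[ d(a^{-1}o_p,x'o_{p'})\ge d(a^{-1}o_p,o_{p'})+|x'|-\kappa'. \]
Together these imply \eqref{straight}. After we apply $g_p^{-1}$, the configuration depends only on the edge $y$, so $\kappa'$ is uniform.
\end{proof}

\subsection{The second choice of subgroups}

Write $(u|u')_w$ for the Gromov product. Fix $\delta$ so that $(u|u'')_w\ge\min\{(u|u')_w,(u'|u'')_w\}-\delta$ in $\Hn$, and put
\[ L=4\kappa+8\delta. \]
Consider the elements $r(x)^{-1}x\,r'(x)^{-1}$, where $x\in\wh H_v$ satisfies $d(o,xo)\le L$ and each of $r,r'$ is either some $r_y$ or the trivial homomorphism. There are finitely many of them. Choose a normal subgroup $J_v$ of finite index in $\wh H_v$ which contains none of the nontrivial ones. For $y$ running from $v$ to $w$, define
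\[ E_y=\wh E_y\cap J_v\cap c_yJ_wc_y^{-1},\qquad H_v=J_v\cap\bigcap_{y\text{ leaving }v}r_y^{-1}(E_y). \]
These groups have finite index in $\wh E_y$ and $\wh H_v$ respectively. They satisfy $E_y<H_v$ and $E_{\bar y}=c_y^{-1}E_yc_y$.

\begin{lem}\label{long}
Let each of $(\wh E,E)$ and $(\wh E',E')$ be either a pair of trivial groups or $(\wh E_y,E_y)$ for an edge $y$ leaving $v$. If $h\in H_v$ does not lie in $EE'$, then $d(o,xo)>L$ for all $x\in\wh Eh\wh E'$.
\end{lem}

\begin{proof}
Let $r,r'$ be the retractions onto $\wh E,\wh E'$. Suppose $h=axb$ with $a\in\wh E$, $b\in\wh E'$ and $d(o,xo)\le L$. The elements $h$, $r(h)$ and $r'(h)$ lie in $J_v$.

Unless the two pairs come from the same edge, we have $r(h)=a\,r(x)$ and $r'(h)=r'(x)b$. Then
\[ r(h)^{-1}h\,r'(h)^{-1}=r(x)^{-1}x\,r'(x)^{-1}. \]
This element lies in $J_v$, so it is trivial, and $h=r(h)r'(h)\in EE'$. If the pairs come from the same edge, then $r(h)^{-1}h=b^{-1}\bigl(r(x)^{-1}x\bigr)b$. Since $J_v$ is normal, $r(x)^{-1}x$ lies in $J_v$ and is trivial. Thus $h=r(h)\in E$.
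\end{proof}

\subsection{The group and its representations}

Let $\Gamma$ be the quotient of the free product of $F$ and copies of the groups $H_v$ by the relations
\begin{equation}\label{relation}
a^{(v)}=f_y\,(c_y^{-1}ac_y)^{(w)}f_y^{-1},\qquad a\in E_y,
\end{equation}
for all edges $y$ from $v$ to $w$. The superscripts indicate the copy in which an element lies. The group $\Gamma$ is finitely generated, and killing the $H_v$ retracts it onto $F$. A realization $(\rho,g)$ determines a representation $\wh\rho:\Gamma\to G$ by
\[ \wh\rho|_F=\rho,\qquad \wh\rho(h^{(v)})=g_vhg_v^{-1}. \]

Conversely, by Theorem \ref{ks} and (D), the representations of $\Gamma$ which are conjugate to the inclusion on each $H_v$ form an open subspace of $\Hom(\Gamma,G)$. On this subspace we may use the conjugating elements $g_v$ as coordinates for the restrictions to the $H_v$. The relations \eqref{relation} then say that $g_v^{-1}\rho(f_y)g_wc_y^{-1}$ commutes with $E_y$. By Lemma \ref{overlap} and (C), these equations generate the same ideal as \eqref{edge}. This proves the following.

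\begin{prop}\label{open}
The map $(\rho,g)\mapsto\wh\rho$ is a $G$-equivariant open embedding of $\Real(Y)$ in $\Hom(\Gamma,G)$.
\end{prop}

\section{Discreteness}\label{discrete}

Fix a separated realization. We study $\wh\rho$ by a broken geodesic argument, as in the combination theorems of Gitik \cite{Gi} and Baker and Cooper \cite{BC}.

The kernel of $\Gamma\to F$ is generated by the subgroups $H_p=fH_vf^{-1}$, where $p=(f,v)$. If a lift of $y$ runs from $p$ to $p'$, then $E_{pp'}=fE_yf^{-1}$ lies in both $H_p$ and $H_{p'}$. For non-adjacent vertices let $E_{pp'}$ be trivial. Since $\wh\rho$ embeds $H_p$ in $\wh H_p$, we use the same letter for an element of $H_p$ and its image.

Consider a product $h_1\cdots h_m$ with $h_j\in H_{p_j}$. Put $E_j=E_{p_jp_{j+1}}$ for $0<j<m$, let $E_0$ and $E_m$ be trivial, and define $\wh E_j$ in the same way. Call the product \emph{reduced} if $p_j\ne p_{j+1}$ and $h_j\notin E_{j-1}E_j$ for all $j$. A product which is not reduced can be shortened, by merging two letters or by absorbing $h_j$ into its neighbors. So every $\gamma\in\Gamma$ can be written as
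\[ \gamma=h_1\cdots h_mf, \]
where the product is reduced, $m\ge0$, and $f\in F$.

Given any such expression, write $h_j=b_j'x_jb_j$, where $b_j'\in\wh E_{j-1}$, $b_j\in\wh E_j$, and $x_j$ is shortest in $\wh E_{j-1}h_j\wh E_j$. By Lemma \ref{long}, $|x_j|>L$. Moving an element of $E_j$ from the end of $h_j$ to the start of $h_{j+1}$ does not affect the $x_j$. Since $E_j$ has finite index in $\wh E_j$, we may therefore assume that $|b_j|$ is bounded independently of $\gamma$. Put $a_j=b_jb'_{j+1}\in\wh E_j$ for $0<j<m$, and put $a_0=a_m=x_0=x_{m+1}=1$.

Fix a vertex $v_0$ of $Y$, and let $p_0=(1,v_0)$ and $p_{m+1}=(f,v_0)$. For $0\le j\le m+1$ define
\[ u_j=x_0a_0\cdots x_{j-1}a_{j-1}\,o_{p_j},\qquad w_j=x_0a_0\cdots x_{j-1}a_{j-1}x_j\,o_{p_j}. \]
The broken geodesic through $u_0=w_0,u_1,w_1,\dots,u_{m+1}=w_{m+1}$ runs from $o_{p_0}$ to $\wh\rho(\gamma)o_{p_0}$. Its length is
\[ \ell=\sum_{j=1}^m|x_j|+\sum_{j=0}^m d(o_{p_j},a_jo_{p_{j+1}})\ \ge\ mL. \]

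\begin{lem}\label{chain}
We have $d(o_{p_0},\wh\rho(\gamma)o_{p_0})\ge\ell/2$.
\end{lem}

\begin{proof}
By Lemma \ref{corner}, for $0\le j\le m$,
\[ d(u_j,w_{j+1})\ge d(u_j,w_j)+d(w_j,u_{j+1})+d(u_{j+1},w_{j+1})-\kappa. \]
For $1\le j\le m$ it follows that
\begin{equation}\label{shortcut}
d(u_j,u_{j+1})\ge d(u_j,w_j)+d(w_j,u_{j+1})-\kappa>L-\kappa,
\end{equation}
and that $(u_{j-1}|w_j)_{u_j}\le\kappa/2$ and $(w_j|u_{j+1})_{u_j}>L-\kappa/2$. Hence
\begin{equation}\label{angle}
(u_{j-1}|u_{j+1})_{u_j}\le\kappa/2+\delta .
\end{equation}
We claim that $(u_0|u_{j+1})_{u_j}\le\kappa/2+2\delta$. For $j=1$ this follows from \eqref{angle}. If it holds for $j-1$, then
\[ (u_0|u_{j-1})_{u_j}=d(u_{j-1},u_j)-(u_0|u_j)_{u_{j-1}}>L-\tfrac32\kappa-2\delta>\kappa/2+2\delta, \]
and \eqref{angle} gives the claim for $j$. Thus
\[ d(u_0,u_{j+1})\ge d(u_0,u_j)+d(u_j,u_{j+1})-\kappa-4\delta. \]
Summing and using \eqref{shortcut}, we get $d(u_0,u_{m+1})\ge\ell-m(2\kappa+4\delta)\ge\ell/2$.
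\end{proof}

In particular $\wh\rho(\gamma)\ne1$ when $m\ge1$. Since $\rho$ is faithful, so is $\wh\rho$.

Next write $p_j=(f_j,v_j)$ and $h_j=f_j\bar h_jf_j^{-1}$, where $\bar h_j\in H_{v_j}$, and put $\phi_j=f_j^{-1}f_{j+1}$. Then $\gamma=\phi_0\bar h_1\phi_1\cdots\bar h_m\phi_m$. Because the $b_j$ are bounded, $|h_j|$ exceeds $|x_j|+d(o_{p_{j-1}},a_{j-1}o_{p_j})$ by at most a constant. Similarly, $d(o,\rho(\phi_j)o)$ exceeds $d(o_{p_j},a_jo_{p_{j+1}})$ by at most a constant, since $a_j=1$ unless $p_j$ and $p_{j+1}$ are adjacent. So there is a constant $R$, independent of $\gamma$, with
\[ m+\sum_j d(o,\bar h_jo)+\sum_j d(o,\rho(\phi_j)o)\ \le\ R(\ell+1). \]
The groups $H_v$ and $\rho(F)$ are discrete. By Lemma \ref{chain}, only finitely many $\gamma$ move $o_{p_0}$ by less than a given distance, so $\wh\rho$ is discrete. If $\rho$ is convex cocompact, the same inequality bounds the word length of $\gamma$ linearly in $\ell$, and $\wh\rho$ is convex cocompact.

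Finally, an element of finite order in $\Gamma$ lies in the kernel of $\Gamma\to F$. If it is nontrivial, choose a product $h_1\cdots h_m$ representing one of its conjugates, with $m$ as small as possible. The $H_p$ are torsion-free, so $m\ge2$. Every cyclic permutation of this product is reduced, and hence so is every power of it. These powers are nontrivial, which is a contradiction.

We collect the results of the last two sections.

\begin{thm}\label{combination}
Let $Y$ be a rational beaded framework over $F$ which has a separated realization. There are a finitely generated torsion-free group $\Gamma$ containing $F$ as a retract, and a $G$-equivariant open embedding $\Real(Y)\to\Hom(\Gamma,G)$, $(\rho,g)\mapsto\wh\rho$, with $\wh\rho|_F=\rho$. For every separated realization, $\wh\rho$ is discrete and faithful, and it is convex cocompact if $\rho$ is.
\end{thm}

\section{Computing with rotations}\label{rotations}

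We now express addition and multiplication by relations among rotations. Encoding arithmetic by incidences goes back to von Staudt, and encoding incidences by half-turns is the method of \cite{Bac,KM1}.

Let $\R^3$ be the span of $e_1,e_2,e_3$, and regard its rotation group $SO(3)$ as a subgroup of $G$. For nonzero $a\in\R^3$, let $h_a$ be the half-turn about $a$. Put
\[ z(x)=h_{e_1+xe_2}\,h_{e_1}. \]
This is the rotation of the $(e_1,e_2)$-plane through the angle $2\arctan x$. The map $z$ identifies $\R$ with an open subset of the circle $Z$ of all rotations of that plane. The entries of $z(x)$ are rational functions of $x$ with denominator $1+x^2$.

A \emph{word} in the variables $z_i=z(x_i)$ is an expression
\begin{equation}\label{word}
W=c_0\,z_{i_1}c_1\,z_{i_2}\cdots z_{i_r}c_r,\qquad r\ge 1,
\end{equation}
with constants $c_j\in G$. Its \emph{partial products} are $\lambda_j=c_0z_{i_1}\cdots z_{i_{j-1}}c_{j-1}$, for $1\le j\le r$. If $u,u'\in k^3$ are orthonormal, there is a rational $c\in SO(3)$ with $ce_1=u$ and $ce_2=u'$. Then $h_{u+xu'}=c\,z(x)\,h_{e_1}c^{-1}$ is a word in $z(x)$ with rational constants.

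The next lemma is the classical three reflections theorem, with attention paid to multiplicities.

\begin{lem}\label{three}
On the set of triples of nonzero vectors $a,b,c\in\R^3$ which are not mutually orthogonal, the equations $(h_ah_bh_c)^2=1$ and $\det(a,b,c)=0$ define the same analytic subspace.
\end{lem}

\begin{proof}
Regard vectors as imaginary quaternions. Then $h_ah_bh_c$ is conjugation by $q=abc$, whose real part is $-\det(a,b,c)$. The imaginary part of $q$ vanishes only when $a,b,c$ are mutually orthogonal. The unit quaternions cover $SO(3)$, so the first equation has the same ideal as $\operatorname{Im}(q^2)=2\operatorname{Re}(q)\operatorname{Im}(q)=0$. Where $\operatorname{Im}(q)\ne0$, this ideal is generated by $\operatorname{Re}(q)$.
\end{proof}

Now observe that
\begin{align*}
\det\bigl(e_2+xe_1,\ e_3+ye_2,\ e_3-we_1\bigr)&=xy-w,\\
\det\bigl(e_1+xe_3,\ e_2+ye_3,\ \tfrac{1}{\sqrt2}(e_1+e_2)+we_3\bigr)&=w-\tfrac1{\sqrt2}(x+y).
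\end{align*}
Neither triple is ever mutually orthogonal. In the first, the last two vectors have inner product $1$. In the second, orthogonality of the first two vectors forces $x=0$ or $y=0$, and then one of them has inner product $1/\sqrt2$ with the third. So each of the equations $xy=w$ and $x+y=\sqrt2\,w$ is equivalent to an equation $W=1$, where $W$ is a word in $z(x),z(y),z(w)$ with rational constants. For a constant $s$, the equation $x=s$ is equivalent to $z(x)z(s)^{-1}=1$.

Any polynomial system over $k$ can be rewritten using equations of these three kinds, by adding a variable for each intermediate step in the evaluation of the polynomials. The new variables are polynomials in the old ones, so the solution space does not change. We can treat some of the variables as parameters, by imposing further equations $x_i=s_i$. This gives the following proposition.

\begin{prop}\label{words}
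Let $X\subset\R^N\times\R^l$ be defined by polynomials over $k$, and let $X_s$ be its fiber over $s\in\R^l$. After adding variables, there is a finite list of words such that $x\mapsto(z(x_i))_i$ identifies $X_s$ with the space of solutions, with all $z_i\in z(\R)$, of the equations $W=1$. Only the constants of these words depend on $s$. They are continuous in $s$, and are rational when $s\in k^l$.
\end{prop}

\section{From equations to frameworks}\label{assembly}

Both theorems of the introduction are cases of the following one. Let $\Pi$ be a finitely generated torsion-free group, possibly trivial. Let
\[ \X\subset\Hom(\Pi,G)\times\R^N\times\R^l \]
be defined by polynomials over $k$ in the matrix entries and the coordinates. We write its points as $\omega=(\sigma,x,s)$ and its fibers over $\R^l$ as $\X_s$.

\begin{thm}\label{general}
Let $\omega_0=(\sigma_0,x_0,s_0)\in\X$, where $\sigma_0$ is discrete and faithful with an invariant component. Let $s_j\in k^l$ and $\emptyset\ne K_j\subset\X_{s_j}$, for $j\geq 1$. Suppose that every sequence $\omega_j\in K_j$ converges to $\omega_0$, with its first coordinate converging properly. Then for all large $j$ there are a finitely generated torsion-free group $\Gamma$ containing $\Pi$ as a retract, a neighborhood $U$ of $K_j$ in $\X_{s_j}$, and representations $\wh\rho_\omega:\Gamma\to G$, $\omega\in U$, with the following properties.
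\begin{enumerate}
\item The map $(g,\omega)\mapsto g\wh\rho_\omega g^{-1}$ is an open embedding of $G\times U$ in $\Hom(\Gamma,G)$.
\item For $\omega=(\sigma,x,s_j)\in K_j$, the representation $\wh\rho_\omega$ extends $\sigma$ and is discrete and faithful. It is convex cocompact if $\sigma$ is.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section. Let $\Omega_0$ be the invariant component. Let $A\subset S$ be the fixed set of $Z$, a sphere of dimension $n-3\ge1$. Let $G_A$ be the subgroup of $G$ fixing $e_1$ and $e_2$. It is a copy of $\Isom(\mathbb{H}^{n-2})$, it commutes with $Z$, and its rational elements are dense in it. After conjugating by an element of $G(k)$, we may assume that $A$ meets $\Omega_0$.

\subsection{The words}

The elements $\gamma$ for which $\gamma A$ meets $\Omega_0$ form a neighborhood of the identity in $G$. Since $\mathfrak g$ is simple, the conjugates of the Lie algebra of $Z$ by these elements span $\mathfrak g$. Choose rational elements $\gamma_1,\dots,\gamma_{\dim G}$ of this neighborhood which give a basis. Then
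\[ \theta\mapsto\prod_i\gamma_i\,z(\theta_i)\,\gamma_i^{-1} \]
is an analytic chart for $G$ at the identity. For each generator $\pi$ of $\Pi$, choose $c_\pi\in G(k)$ close to $\sigma_0(\pi)$, introduce new variables $\theta_{\pi,i}$, and put
\[ W_\pi=\Bigl(\prod_i\gamma_i\,z(\theta_{\pi,i})\,\gamma_i^{-1}\Bigr)c_\pi. \]
Substitute $\sigma(\pi)=W_\pi$ in the equations of $\X$, including the relations of $\Pi$, and clear the denominators $1+\theta_{\pi,i}^2$. This identifies a neighborhood of $\omega_0$ in $\X$ with an open subset of a space $X$ of the kind considered in Proposition \ref{words}. We now work with $X$.

We have two kinds of words: the $W_\pi$, and the words $W$ which Proposition \ref{words} provides for the equations of $X_s$. We may assume that
\begin{equation}\label{meets}
\lambda A\cap\Omega_0\ne\emptyset\quad\text{for every partial product $\lambda$, evaluated at $\omega_0$.}
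\end{equation}
For $W_\pi$ this holds if $c_\pi$ is close enough to $\sigma_0(\pi)$, because the partial products are then close to the $\gamma_i$. For an equation $W=1$, choose a point on each sphere $\lambda A$, choose $c\in G(k)$ carrying these finitely many points into $\Omega_0$, and replace $W$ with $cWc^{-1}$.

\subsection{The framework}

The group $F$ will be the free product of $\Pi$ and a free group. The free group has $n-1$ letters $a$, and one letter $t$ for each occurrence of a variable in each of our words. To these letters we will assign rational elements $\tau_a,\tau_t\in G_A$.

The graph $Y_s$ has a vertex $0$ and a vertex $i$ for each variable $z_i$. At each of these vertices, and for each letter $a$, it has a loop labeled $(a,\tau_a)$. For each word \eqref{word} it has further vertices $v_1,v_1',\dots,v_r,v_r'$ and the following edges.
\begin{itemize}
\item An edge from $0$ to $v_1$ labeled $(1,c_0)$, and for $j<r$ an edge from $v_j'$ to $v_{j+1}$ labeled $(1,c_j)$.
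\item Edges from $v_j$ to $0$ and from $v_j'$ to $i_j$, both labeled $(t,\tau_t)$, where $t$ is the letter for the $j$th occurrence of a variable in the word.
\item An edge from $v_r'$ to $0$. It is labeled $(1,c_r)$ if the word is an equation, and $(\pi,c_r)$ if the word is $W_\pi$.
\end{itemize}

We will choose the $\tau_a$ to be loxodromic, with attracting fixed points spanning the orthogonal complement of $e_1$ and $e_2$. An isometry commuting with all of them fixes these $n-1\ge3$ points, and so is the identity on their span. Their common centralizer is therefore the orthogonal group $O(2)$ of the $(e_1,e_2)$-plane.

The space $\Real(Y_s)$ is the product of $G$ and the subspace where $g_0=1$. On this subspace the loops say that $\rho(a)=\tau_a$ and, by (C), that $g_i\in O(2)$. We restrict to the open set where every $z_i=g_i$ lies in $z(\R)$. The two edges labeled $(t,\tau_t)$ say that
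\[ \rho(t)=g_{v_j}\tau_t,\qquad g_{v_j'}=g_{v_j}\tau_t\,z_{i_j}\tau_t^{-1}=g_{v_j}z_{i_j}. \]
It follows that $g_{v_j}$ is the partial product $\lambda_j$. The last edge then says that $W=1$, or that $\rho(\pi)=W_\pi$. The relations of $\Pi$ already hold on $X_s$. So, apart from the equations $W=1$, the edges only express the remaining coordinates as functions of the $z_i$. We obtain an equivariant open embedding
\begin{equation}\label{embed}
G\times X_s\to\Real(Y_s).
\end{equation}
The realization $(\rho_\omega,g_\omega)$ attached to $\omega\in X$ depends continuously on $\omega$.

\subsection{Choosing the constants}

The computation above is valid for any choice of the $\tau_t$ in $G_A$. We use this freedom to make $\rho_{\omega_0}$ discrete and faithful.

For each free letter $t$, of either kind, we have $\rho_{\omega_0}(t)=\lambda_t\tau_t$, where $\lambda_t$ is a partial product or the identity. The element $\lambda_t$ does not depend on the $\tau$'s. By \eqref{meets} we can choose distinct points $\xi_t^\pm\in A$ so that $\xi_t^-$ and $\lambda_t\xi_t^+$ lie in $\Omega_0$. Nonempty open subsets of $A$ are uncountable, so we can arrange that all the points $\xi_t^-$ and $\lambda_t\xi_t^+$ lie in different $\sigma_0(\Pi)$-orbits. We can also arrange that the $n-1$ points $\xi_a^+$ are linearly independent.

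Choose balls $B_t^-$ about $\xi_t^-$ and $B_t^+$ about $\lambda_t\xi_t^+$, in $\Omega_0$, so small that their $\sigma_0(\Pi)$-translates are pairwise disjoint. Let $\tau_t\in G_A$ be a rational element close to a long translation from $\xi_t^-$ to $\xi_t^+$. Then $\lambda_t\tau_t$ maps the closure of $S\setminus B_t^-$ into the interior of $B_t^+$, and the $\tau_a$ have the property required above.

By Lemma \ref{klein}, $\rho_{\omega_0}$ is discrete and faithful with an invariant component. Apply Proposition \ref{beads} to this realization of $Y_{s_0}$. For any sequence $\omega_j\in K_j$, Lemma \ref{klein} shows that $\rho_{\omega_j}\to\rho_{\omega_0}$ properly. Since the sequence is arbitrary, the following holds for all large $j$. The subdivided framework $Y_{s_j}$ is rational and beaded, every $\omega\in K_j$ gives a separated realization, and $\rho_\omega$ is convex cocompact if its restriction to $\Pi$ is. Theorem \ref{combination} and \eqref{embed} now complete the proof of Theorem \ref{general}. \qed

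\section{Prescribing the deformation space}\label{spaces}

We can now prove Theorem \ref{main}. Choose a primitive element for the field generated by the coefficients of the equations of $X$. Replace it with a new variable, and add its minimal polynomial to the equations. This polynomial has simple roots, so $X$ is an open and closed subspace of the resulting space. We may therefore assume that $X$ is defined by polynomials $P_i$ over $\mathbb{Q}$.

Choose $d$ greater than all of their degrees, and let $\X\subset\R^N\times\R$ be defined by the polynomials
\begin{equation}\label{cone}
s^dP_i(x/s).
\end{equation}
Then $\X$ contains the origin, and for $s\neq0$ multiplication by $s$ is an isomorphism from $X$ to $\X_s$. Let $K'$ be a compact neighborhood of $K$ in $X$. Apply Theorem \ref{general} with $\Pi$ trivial, $\omega_0$ the origin, $s_j=1/j$ and $K_j=s_jK'$. Restricting the resulting family to the interior of $K'$ gives the main assertion of Theorem \ref{main}.

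Part (\ref{m1}) is the case where $K$ is a point, and part (\ref{m2}) is the case where $X$ is defined by $x^2=0$.

For part (\ref{m3}) take $K=X$. We must show that the image of $G\times X$ is closed. Suppose that $g_i\rho_{x_i}g_i^{-1}$ converges. We may assume that $x_i\to x$. If the $g_i$ were unbounded, the points $g_i^{-1}o$ would accumulate at a point of $S$ fixed by $\rho_x(\Gamma)$. There is no such point, since $\rho_x(\Gamma)$ contains a conjugate of the non-elementary group $H_v$. So the limit is conjugate to $\rho_x$.

Every real algebraic set is homeomorphic to one defined by polynomials with real algebraic coefficients \cite[Theorem 1]{PR}. Every closed smooth manifold is diffeomorphic to a real algebraic set, by the theorem of Nash and Tognoli \cite{To}. Thus part (\ref{m4}) follows from part (\ref{m3}). \qed

\section{Rigid groups and degenerate groups}\label{degenerate}

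It remains to prove Theorem \ref{second}. For part (\ref{s1}), let $\sigma_0$ be the inclusion of $\Pi$. Define $\X\subset\Hom(\Pi,G)$ by requiring each matrix entry of each generator to satisfy the minimal polynomial of its value at $\sigma_0$. Then $\sigma_0$ is a reduced isolated point of $\X$. A constant sequence converges properly, so Theorem \ref{general} applies with $N=l=0$ and $K_j=\{\sigma_0\}$. Near the resulting representation, $\Hom(\Gamma,G)$ is a single reduced orbit. The representation is therefore infinitesimally rigid.

For part (\ref{s2}), let $G_3$ be the identity component of the subgroup of $G$ fixing $e_4,\dots,e_n$. It is the group of orientation-preserving isometries of a copy of $\mathbb{H}^3$. Take a closed orientable hyperbolic $3$-manifold which fibers over the circle. By local rigidity, its holonomy can be conjugated in $G_3$ to have algebraic entries. Let $\Pi$ be the fundamental group of the fiber and $\sigma_0$ the restriction of the holonomy. Then $\sigma_0$ is geometrically infinite, with limit set $\partial\mathbb{H}^3$. Its domain of discontinuity in $S$ is connected when $n\ge5$, and consists of two invariant open balls when $n=4$.

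We use two facts from dimension $3$. First, $\sigma_0$ is a limit of quasi-Fuchsian representations \cite{Th}. Second, any sequence of discrete faithful representations $\sigma_j:\Pi\to G_3$ converging to $\sigma_0$ also converges geometrically to $\sigma_0(\Pi)$, because this group is topologically tame and its limit set is all of $\partial\mathbb{H}^3$ \cite{Can}.

Such a sequence converges properly. Indeed, take $o\in\mathbb{H}^3$ and suppose that $\sigma_j(f_j)o$ is bounded. A subsequence of $\sigma_j(f_j)$ then converges to some $\sigma_0(f)$, so $\sigma_j(f^{-1}f_j)\to1$. By J\o rgensen's inequality, $f_j=f$ for large $j$ in this subsequence. For distinct $f_j$, all accumulation points therefore lie in $\partial\mathbb{H}^3=\Lambda(\sigma_0)$.

The space $\Hom(\Pi,G_3)$ is smooth at the irreducible representation $\sigma_0$. Choose matrix entries $\mu_1,\dots,\mu_l$ which are local coordinates there, and let $M_i$ be the minimal polynomial of $\mu_i(\sigma_0)$. Define $\X'\subset\Hom(\Pi,G)\times\R^l$ by requiring that $\sigma$ fix $e_4,\dots,e_n$ and that
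\[ M_i(\mu_i)\,(\mu_i-s_i')=0,\qquad 1\le i\le l. \]
Quasi-Fuchsian representations form an open subset of $\Hom(\Pi,G_3)$. So we can choose quasi-Fuchsian $\sigma_j\to\sigma_0$ for which each $\mu_i(\sigma_j)$ lies in $\mathbb{Q}$ and is not a root of $M_i$. Both $\sigma_0$ and $\sigma_j$ are then reduced isolated points of the fiber of $\X'$ over $\mu(\sigma_j)$.

Let $\X$ be the product of $\X'$ and the space defined by \eqref{cone}. Let $\omega_0$ be the point given by $(\sigma_0,\mu(\sigma_0))$ and the origin. Apply Theorem \ref{general} with parameters $(\mu(\sigma_j),1/j)$ and with
\[ K_j=\{\sigma_0,\sigma_j\}\times\tfrac1jX. \]
We obtain a group $\Gamma$ and two open copies of $X$ in $\Hom(\Gamma,G)/G$, which are closed by the argument of Section \ref{spaces}. Both consist of discrete faithful representations, and the representations extending $\sigma_j$ are convex cocompact.

The subgroup $\Pi$ is a retract of $\Gamma$, so it is undistorted. A finitely generated undistorted subgroup of a geometrically finite subgroup of $G$ is geometrically finite \cite[Corollary 1.6]{Hr}. Since $\sigma_0$ is not geometrically finite, none of the representations extending $\sigma_0$ is geometrically finite. \qed

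\end{document}
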